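\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{Int}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Mean Convex Isotopies]{Mean Convex Isotopies\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 53E10, 57R52.}

\begin{document}

\begin{abstract}
Let $M_0$ and $M_1$ be closed, connected, embedded hypersurfaces of positive
mean curvature in $\RR^{m+1}$, where $m\ge 5$. We show that if they are
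isotopic, then they are isotopic through hypersurfaces of positive mean
curvature. In particular, the space of mean convex embedded $m$-spheres is
path-connected. The same holds for mean convex regions in manifolds of
nonnegative Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}

A closed, connected, embedded hypersurface $M\subset\RR^{m+1}$ is called
{\bf mean convex} if its mean curvature vector is nowhere zero and points into
the compact region $K$ bounded by $M$. To classify such hypersurfaces up to
deformation, one has to answer two questions. Which isotopy classes contain a
mean convex hypersurface? And can two mean convex hypersurfaces in the same
class be joined through mean convex hypersurfaces?

The first question was answered by Lawson and Michelsohn~\cite{LM}. If $M$ is
mean convex, then $\pi_1(M)\to\pi_1(K)$ is onto. Conversely, for $m\ge4$, every
hypersurface with that property is isotopic to a mean convex one.

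The second question has been studied using mean curvature flow with surgery.
Buzano, Haslhofer, and Hershkovits proved that the space of $2$-convex embedded
$m$-spheres in $\RR^{m+1}$ is path-connected~\cite{BHH1}, and they found the
components of the space of $2$-convex tori~\cite{BHH2}. Here {\bf $2$-convex}
means that the two smallest principal curvatures have positive sum, which is
the same as mean convex only when $m=2$. Buzano and Maillot~\cite{BM} treated
spheres and Heegaard tori in $3$-manifolds of nonnegative Ricci curvature.
These are extrinsic analogs of Marques's theorem~\cite{Marques} about positive
scalar curvature on $3$-manifolds. The surgery theory on which they rest
requires $2$-convexity, and to our knowledge the question has been open for
every $m\ge3$, even for spheres. The analogy with scalar curvature might
suggest a negative answer, since the space of metrics of positive scalar
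curvature on a high-dimensional sphere is often
disconnected~\cite{Hitchin,Carr}.

Our main result is that the answer is positive in high dimensions:

\begin{theorem}\label{intro-theorem}
Let $m\ge5$, and let $M_0$ and $M_1$ be closed, connected, embedded, mean convex
hypersurfaces in $\RR^{m+1}$. If $M_0$ and $M_1$ are isotopic, then they are
isotopic through mean convex hypersurfaces. In particular, the space of mean
convex embedded $m$-spheres in $\RR^{m+1}$ is path-connected.
\end{theorem}

Together with~\cite{LM}, this completes the classification for $m\ge5$: the
components of the space of mean convex hypersurfaces correspond bijectively to
the isotopy classes for which $\pi_1(M)\to\pi_1(K)$ is onto. For $m\le4$, we
reduce the question to a purely topological one, which we do not settle; see
Remark~\ref{low-remark}.

Part of our argument resembles one of Hershkovits and White~\cite{HW1}. They sweep
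out a region by a mean convex flow, show that the flow clears out, and use the
fact that its singularities are cylinders $\Ss^{m-j}\times\RR^j$ with $j\le m-1$
to control the changes in topology (cf.~\cite{White-top}). From the cylinders
they obtain an entropy bound. We use their weak flows and their Clearing Out
Theorem. To obtain an isotopy, we first turn
the clearing out into a smooth sweepout by mean convex hypersurfaces whose
singularities are critical points of index $j\le m-1$. We then keep each neck
from pinching by adding a logarithmic pole to the sweepout function. The region
that results turns out to depend only on topological data.

Several ingredients have predecessors. Functions like our sweepouts were
constructed by Sha~\cite{Sha}, Wu~\cite{Wu}, and Gromov~\cite{Gromov}, and we use
Harvey and Lawson's notion of the core of a region~\cite{HL}. Attaching a thin
mean convex handle is due to Lawson and Michelsohn~\cite{LM}; what we need in
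addition is that passing a critical point of a sweepout gives the same result.
Combining handle attachment with Cerf theory is familiar from Stein
geometry~\cite{CE} and from positive scalar curvature~\cite{Walsh,Frenck}.

\section{Proof of the Isotopy Theorem}

Let $N$ be a Riemannian manifold of dimension $m+1\ge3$, and let $X$ be a smooth
vectorfield on $N$. By a {\bf region} we mean a compact codimension-zero
submanifold $K$ of $N$ with smooth boundary. Let $\nu$ be the outward unit normal
of $\partial K$ and $H=\operatorname{div}\nu$. We call $K$
{\bf $X$-mean-convex} if
\[
   H-\langle X,\nu\rangle>0 \quad\text{on $\partial K$},
\]
and we then write $[K]$ for its path component in the space of $X$-mean-convex
regions. We say that $K$ {\bf clears out} if it disappears in finite time under
the weak flow with normal velocity $\vec H+X^\perp$
(Definition~\ref{weak-def}).

\begin{theorem}\label{main-theorem}
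Let $m\ge5$, and let $K_0$ and $K_1$ be connected $X$-mean-convex regions in $N$
that clear out. If $K_0$ and $K_1$ are isotopic, then $[K_0]=[K_1]$.
\end{theorem}

By Theorem~\ref{clearing-theorem}, clearing out is automatic if $N$ is complete
with nonnegative Ricci curvature and $X=0$, or if $N=\RR^{m+1}$ and $X=x/2$.
We first deduce the theorem of the introduction.

\begin{proof}[Proof of Theorem~\ref{intro-theorem}]
An isotopy from $M_0$ to $M_1$ extends to an isotopy of the regions they bound, so
the first assertion is the case $N=\RR^{m+1}$, $X=0$ of
Theorem~\ref{main-theorem}. If $M$ is homeomorphic to a sphere, then the region
$K$ that it bounds is contractible by van Kampen's theorem and Alexander
duality. Since $m+1\ge6$, $K$ is diffeomorphic to a
ball~\cite[\S9]{Milnor}. Hence it is isotopic to a round ball~\cite{Palais}, and
the first assertion applies.
\end{proof}

For a smooth function $f$ and a hyperplane $T\subset T_xN$, put
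\[
  \Ll_Tf=\tr_T\nabla^2f-\langle X,\nabla f\rangle,
  \qquad
  \Ll f(x)=\min_T \Ll_Tf .
\]
If $\nabla f\ne0$ and $T=(\nabla f)^\perp$, then
\begin{equation}\label{level-eq}
   \Ll_Tf=|\nabla f|\,(H-\langle X,\nu\rangle),
\end{equation}
where $H$ and $\nu$ refer to the sublevel set of $f$.

A {\bf Morse function} on a region $K$ will mean a smooth positive function
that is constant on $\partial K$ and smaller in the interior, and whose critical
points are interior and nondegenerate. Critical values are allowed to coincide.
A Morse function is {\bf admissible} if all its critical points have index at
most $m-1$. It is a {\bf sweepout} if $\Ll f>0$ on $K$. At a critical point of a
sweepout, the $m$ smallest eigenvalues of the Hessian have positive sum, so at
least two eigenvalues are positive. Thus sweepouts are admissible.

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
Since $K_0$ and $K_1$ clear out, they carry sweepouts $f_0$ and $f_1$
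(Theorem~\ref{sweepout-theorem}).

In Section~\ref{handle-section}, we associate to each admissible Morse function
$f$ on a connected region $K$, whether or not $K$ is $X$-mean-convex, a component
$c(K,f)$ of the space of $X$-mean-convex regions. By
Theorem~\ref{handle-theorem}, $c$ is constant along paths of such pairs, it does
not change when critical points of indices $j$ and $j+1\le m-1$ are born or die,
and
\begin{equation}\label{ends-eq}
    c(K_0,f_0)=[K_0], \qquad c(K_1,f_1)=[K_1].
\end{equation}

Let $\phi_s$, $s\in[0,1]$, be an ambient isotopy with $\phi_0$ the identity and
$\phi_1(K_0)=K_1$, and let $g=f_1\circ\phi_1$. The pairs
$(\phi_s(K_0),\,g\circ\phi_s^{-1})$ form a path, so
\[
     c(K_0,g)=c(K_1,f_1).
\]
Now $f_0$ and $g$ are admissible Morse functions on the same manifold $K_0$, which
has dimension at least $6$. By Theorem~\ref{igusa-theorem}, they are joined by a
path of admissible Morse functions, interrupted by finitely many births and
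deaths of the kind just described. Hence $c(K_0,f_0)=c(K_0,g)$, and the theorem
follows from~\eqref{ends-eq}.
\end{proof}

\begin{corollary}
Let $m\ge5$, and let $K_0$ and $K_1$ be isotopic connected regions. Suppose either
that $N=\RR^{m+1}$, $X=x/2$, and the boundaries are self-shrinkers, or that $N$ is
closed with positive Ricci curvature, $X=0$, and the boundaries are minimal and
nonempty. Then there is an isotopy $K_s$ from $K_0$ to $K_1$ such that $K_s$ is
$X$-mean-convex for $0<s<1$.
\end{corollary}

\begin{proof}
If the boundary is pushed inward with speed $\varphi$, the derivative of
$H-\langle X,\nu\rangle$ is $J\varphi$, where $J$ is the Jacobi operator. Its
zeroth order coefficient is $|A|^2+\frac12$ in the first case and
$|A|^2+\operatorname{Ric}(\nu,\nu)$ in the second. These are positive, so a
positive first eigenfunction $\varphi$ on each boundary component has
$J\varphi>0$. Thus small inward pushes of $K_0$ and $K_1$ are $X$-mean-convex.
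Apply Theorems~\ref{main-theorem} and~\ref{clearing-theorem}.
\end{proof}

\begin{remark}
The clearing out hypothesis cannot be dropped. Let $N$ be a dumbbell-shaped
sphere with a minimal neck $\Sigma$, let $X=0$, and let $K_0$ be a mean convex
ball containing $\Sigma$. By the maximum principle, every region in $[K_0]$
contains $\Sigma$. So $[K_0]$ contains no small geodesic ball.
\end{remark}

\begin{remark}\label{low-remark}
The assumption $m\ge5$ enters Theorem~\ref{main-theorem} only through
Theorem~\ref{igusa-theorem}. For every $m\ge2$, two connected mean convex regions
in $\RR^{m+1}$ are mean convex isotopic if and only if the pairs $(K_0,f_0)$ and
$(K_1,f_1)$ formed with their sweepouts can be joined by a path with births and
deaths in which no index exceeds $m-1$. We have just proved the ``if'' part.
Conversely, along a mean convex isotopy, sweepouts can be patched together by a
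partition of unity in the parameter, because $\Ll f>0$ is an open convex
condition. A generic small perturbation then gives the required path. For $m=3$
this criterion forbids $3$-handles in deformations of $4$-dimensional
handlebodies, and is closely related to the Andrews--Curtis conjecture;
cf.~\cite{Gompf}.
\end{remark}

\section{Clearing Out and Sweepouts}

This section shows how the flow produces a sweepout. We use the set-theoretic
flows of~\cite{HW1,HW2}.

\begin{definition}\label{weak-def}
A closed subset of $N\times[0,\infty)$, with time slices $Z(t)$, is a {\bf weak
$X$-flow} if it has the following avoidance property. Whenever $\Sigma(t)$,
$t\in[a,b]$, is a smooth family of closed embedded hypersurfaces moving with
normal velocity $\vec H+X^\perp$, and $\Sigma(a)\cap Z(a)=\emptyset$, then
$\Sigma(t)\cap Z(t)=\emptyset$ for all $t\in[a,b]$. A region $K$ {\bf clears out}
if there is a time at which every weak $X$-flow with $Z(0)\subset K$ is empty.
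\end{definition}

In the two cases of the next theorem, all such flows are contained in the biggest
weak $X$-flow $t\mapsto K(t)$ starting from $K$. If $K$ is $X$-mean-convex, then
$K(t')\subset\Int K(t)$ for $t<t'$, and $t\mapsto\partial K(t)$ is also a weak
$X$-flow~\cite{HW2}.

\begin{theorem}\label{clearing-theorem}
Every $X$-mean-convex region with nonempty boundary and no closed component
clears out, provided that
\begin{enumerate}[\upshape\quad(1)]
\item $N=\RR^{m+1}$ and $X=x/2$, or
\item $N$ is complete with nonnegative Ricci curvature and $X=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1), the Clearing Out Theorem of~\cite{HW1} asserts that
$\dist(0,K(t))\to\infty$. Since $K(t)$ lies in the compact set $K$, it is
eventually empty. In case (2), the distance between two compact weak flows is
nondecreasing~\cite{HW2}. Hence
\[
   \dist(K(i+1),\partial K(i))\ge d:=\dist(K(1),\partial K)>0
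\]
for every integer $i\ge0$. A path from $K(i)$ to $\partial K$ crosses each of
$\partial K(1),\dots,\partial K(i-1)$, so $\dist(K(i),\partial K)\ge id$. Thus
$K(i)$ is empty for large $i$.
\end{proof}

We need some elementary properties of $\Ll$. It is superadditive and positively
homogeneous, and
\begin{equation}\label{chain-eq}
   \Ll_T(\theta\circ f)=\theta'(f)\,\Ll_Tf+\theta''(f)\,|\nabla^Tf|^2,
\end{equation}
where $\nabla^Tf$ is the component of $\nabla f$ in $T$. In particular, suppose
that on a compact set $\nabla f\ne0$ and the quantity~\eqref{level-eq} is
positive. Then $\Ll(e^{Cf})>0$ on that set for large $C$. Indeed, $\Ll_Tf$ is
positive when $T$ is near $(\nabla f)^\perp$, and $|\nabla^Tf|$ is bounded below
otherwise.

\begin{theorem}\label{sweepout-theorem}
An $X$-mean-convex region that clears out carries a sweepout.
\end{theorem}

\begin{proof}
Let $\Ff$ be the set of smooth functions $u$ on $K$ with $\Ll u\ge0$, and let
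\[
     Z=\{x\in K: \text{$\Ll u(x)=0$ for every $u\in\Ff$}\}.
\]
This is the core of~\cite{HL}. It is compact. By taking finite sums, we see that
for each compact set disjoint from $Z$, there is a $u\in\Ff$ with $\Ll u>0$ on that
set.

Let $\sigma$ be the signed distance to $\partial K$, negative in $K$. For suitable
$C$ and $\tau>0$, the function $v=e^{C\sigma}$ satisfies $\Ll v>0$ on the collar
$\{-\tau\le\sigma\le0\}$. Compose $v$ with a convex nondecreasing function that
vanishes near $e^{-C\tau}$ and has positive derivative at $1$, and extend by zero.
By~\eqref{chain-eq}, the result lies in $\Ff$ and shows that $Z\subset\Int K$.

We claim that
\begin{equation}\label{barrier-eq}
  \text{if $\varphi|_Z$ has a local maximum at $x\in Z$, then $\Ll\varphi(x)\le0$.}
\end{equation}
Suppose not. After subtracting $\dist(x,\cdot)^4$, we may assume the maximum is
strict. Choose small concentric closed balls $B'\subset\Int B$ about $x$ and a
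number $a<\varphi(x)$ such that $\Ll\varphi>0$ on $B$ and $\varphi<a$ on
$Z\cap(B\setminus\Int B')$. Let $\theta$ be smooth and convex, with $\theta=0$ on
$(-\infty,a]$ and $\theta'>0$ on $(a,\infty)$. Let $\chi$ be supported in $\Int B$
and equal to $1$ near $B'$. Then $h=\chi\cdot(\theta\circ\varphi)$ satisfies
$\Ll h(x)>0$, and $\Ll h\ge0$ on an open neighborhood of $Z$. Adding a large
multiple of a $u\in\Ff$ with $\Ll u>0$ outside that neighborhood gives an element
of $\Ff$ contradicting $x\in Z$. This proves~\eqref{barrier-eq}.

Next we show that the static family $t\mapsto Z$ is a weak $X$-flow. Let
$\Sigma(t)$ be as in Definition~\ref{weak-def}, and let
$\rho(\cdot,t)=\dist(\cdot,\Sigma(t))$. There are constants $\rho_0>0$ and $C$ such
that where $0<\rho<\rho_0$, the function $\rho$ is smooth and
\[
     \partial_t\rho\ge\Delta\rho-\langle X,\nabla\rho\rangle-C\rho .
\]
This is because $\partial_t\rho$ equals the value of
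$\Delta\rho-\langle X,\nabla\rho\rangle$ at the nearest point of $\Sigma(t)$. Let
$\mu(t)=\dist(Z,\Sigma(t))$, and suppose $0<\mu(t)<\rho_0$. At a point of $Z$ that
minimizes $\rho(\cdot,t)$, we have $\Delta\rho-\langle X,\nabla\rho\rangle\ge0$,
since otherwise $\varphi=e^{-C'\rho}$ would violate~\eqref{barrier-eq} for large
$C'$. Thus the Lipschitz function $\mu$ satisfies $\mu'\ge-C\mu$ at almost every
such time, and so it cannot reach zero.

Since $K$ clears out, it follows that $Z$ is empty. Hence there is a smooth $u$
with $\Ll u>0$ on all of $K$. After scaling $u$ and adding a constant, we may
assume that $e^{-C\tau}<u<1$, where $C$ and $\tau$ are as in the definition of $v$.
Let $f$ be a regularized maximum of $u$ and $v$ on the collar, and let $f=u$
elsewhere. Then $f=v$ near $\partial K$ and $f<1$ in the interior. Also $\Ll f>0$,
since a regularized maximum is a convex nondecreasing function of its two
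arguments whose partial derivatives sum to $1$. A small perturbation in the
interior makes $f$ a Morse function.
\end{proof}

\section{Paths of Morse Functions}

Here we state the two facts from differential topology that we use. A
{\bf birth of type $j$} is a generic passage of a path of functions through a
cubic critical point, creating nondegenerate critical points of indices $j$ and
$j+1$. A {\bf death} is a birth traversed backward.

\begin{theorem}[Hatcher, Igusa]\label{igusa-theorem}
Let $K$ be a connected region of dimension $m+1\ge6$. Any two admissible Morse
functions on $K$ are joined by a path that consists of admissible Morse
functions, except for finitely many births and deaths of type at most $m-2$.
\end{theorem}

This is a special case of the parametrized handle exchange
theorem~\cite{Hatcher}, \cite[Chapter~VI, Theorem~1.1]{Igusa}; see
also~\cite{Frenck}. Let $W$ be a $d$-dimensional cobordism with incoming boundary
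$\partial_0W$. Let $\Hh_i$ be the space of functions on $W$ having only
nondegenerate and birth-death critical points, all of index at least $i$. For
one parameter, the theorem says that if $(W,\partial_0W)$ is $i$-connected and
$i\le d-5$, then $\Hh_{i+1}\subset\Hh_i$ induces a bijection on path components.

We apply this to the negatives of our functions, with $W=K$ and
$\partial_0W=\partial K$. An admissible Morse function gives an element of $\Hh_2$,
so $(K,\partial K)$ is $1$-connected. Since $\Hh_0$ is path-connected~\cite{Cerf},
the cases $i=0,1$ show that $\Hh_2$ is path-connected. A generic path in $\Hh_2$ has
the required form. When $K$ is a ball, one can instead use the proof of the
$h$-cobordism theorem~\cite[\S\S7--8]{Milnor}. It reduces an admissible function to
one with a single critical point, and the only births it needs have type $2$.

\begin{theorem}[Cerf]\label{cerf-theorem}
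Let $K$ be connected. Suppose two paths start at the same Morse function, and each
consists of Morse functions except for a single birth of type $j$. Then their
endpoints are joined by a path of Morse functions.
\end{theorem}

This is the uniqueness of births~\cite[Chapter~III]{Cerf}. Cerf shows that every
birth can be deformed to one obtained by inserting a fixed model into a small chart
in which the function is a coordinate. Such a chart can be carried along a path of
Morse functions, and along any path in the set of regular points, which is
connected. Two such charts at the same point are isotopic, up to a reflection
that preserves the model.

\section{Thin Handles}\label{handle-section}

It remains to prove the following theorem, which holds for all $m\ge2$.

\begin{theorem}\label{handle-theorem}
To each admissible Morse function $f$ on a connected region $K\subset N$ one can
assign a path component $c(K,f)$ of the space of $X$-mean-convex regions so that:
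\begin{enumerate}[\upshape\quad(1)]
\item\label{path-item} $c$ is constant along smooth paths of such pairs $(K,f)$.
\item\label{sweep-item} If $f$ is a sweepout, then $c(K,f)=[K]$.
\item\label{birth-item} $c$ is unchanged by a birth of type $j\le m-2$.
\end{enumerate}
\end{theorem}

We will build a region in $c(K,f)$ one critical point at a time. The intermediate
stages are as follows.

\begin{definition}
A {\bf state} is a triple $S=(K,L,f)$, where $K$ is a region, $L\subset\Int K$ is an
$X$-mean-convex region (possibly empty), and $f$ is a smooth function on a
neighborhood in $K$ of $\Omega=K\setminus\Int L$ such that:
\begin{enumerate}[\upshape\quad(1)]
\item $f=0$ on $\partial L$, $f$ is a positive constant on $\partial K$, and $f$ lies
strictly between those values in $\Int\Omega$.
\item The critical points of $f$ in $\Omega$ are interior and nondegenerate, and have
index at most $m-1$.
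\end{enumerate}
We identify functions that agree near $\Omega$. A critical point $q$ is {\bf free}
if every downward gradient trajectory from $q$ reaches $\partial L$.
\end{definition}

A critical point with the lowest critical value is free, and freeness persists under
small deformations of the state.

Let $q$ be a free critical point of index $j$. Let $D$ be the union of $q$ and the
downward trajectories from $q$, continued slightly past $\partial L$. By the stable
manifold theorem, $D$ is a smooth embedded $j$-disk that depends smoothly on the
state. The gradient of $f$ is tangent to $D$, and $\nabla^2f(q)$ is positive definite
on the normal space of $D$ at $q$.

Fix a smooth nondecreasing function $\lambda$ on $(0,\infty)$ with
$\lambda(t)=\log t$ for $t\le1/2$ and $\lambda(t)=0$ for $t\ge1$. Let
$r=\dist(\cdot,D)$, and put
\begin{equation}\label{pole-eq}
      F=f+\eps\,\lambda(r/\delta),
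\end{equation}
with $F=-\infty$ on $D$. Note that $F\le f$, with equality where $r\ge\delta$.

\begin{lemma}\label{pole-lemma}
If $\delta>0$ is small and $\eps>0$ is small depending on $\delta$, then:
\begin{enumerate}[\upshape\quad(1)]
\item\label{state-item} $S'=(K,\,L\cup\{F\le0\},\,F)$ is a state. Its critical points
are those of $S$ other than $q$.
\item\label{levels-item} Suppose that $f(q)<b<f(\partial K)$, that $q$ is the only
critical point in $\{0\le f\le b\}$, that $\Ll f>0$ on that set, and that the
positive eigenvalues of $\nabla^2f(q)$ are all equal. Then $L\cup\{F\le t\}$ is
$X$-mean-convex for every $t\in[0,b]$.
\end{enumerate}
The bound on $\eps$ is locally uniform in $\delta$, and the bounds
for~\eqref{state-item} are locally uniform along smooth families of states.
\end{lemma}

\begin{proof}
Let $U=\Omega\cap\{0<r\le\delta\}$. We take $\delta$ so small that $r$ is smooth on
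$U$, and that $U$ is disjoint from $\partial K$ and from the critical points of $f$.
In case~\eqref{levels-item}, we also arrange that $f<b$ on $U$. Below, $C$ and $c$
denote positive constants independent of $\delta$ and $\eps$.

At a point of $U$, let $e=\nabla r$. Let $\Pi$ be the orthogonal projection onto the
parallel translate of the normal space of $D$ along the shortest geodesic from $D$,
and let $P=\Pi-e\otimes e$. Thus $P$ is an orthogonal projection of rank $m-j\ge1$.
Since $r^2/2$ is smooth and its Hessian along $D$ is the normal projection, we have
$\nabla^2(r^2/2)=\Pi+O(r)$. Therefore
\begin{equation}\label{hess-eq}
    \nabla^2\log r=r^{-2}(P-e\otimes e)+O(r^{-1}).
\end{equation}
Since $\nabla f$ is tangent to $D$,
\begin{equation}\label{normal-eq}
    |\Pi\nabla f|\le Cr .
\end{equation}
Moreover, $\Pi\nabla f=r\,\Pi(\nabla^2f\cdot e)+O(r^2)$. Hence $q$ has a neighborhood
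$V$, independent of $\delta$, such that $f>f(q)/2$ on $V$ and
\begin{equation}\label{near-eq}
    \langle\nabla f,e\rangle>0 \quad\text{on $U\cap V$}.
\end{equation}
If the positive eigenvalues of $\nabla^2f(q)$ are equal, we can also arrange that
\begin{equation}\label{iso-eq}
    |P\nabla f|\le\langle\nabla f,e\rangle \quad\text{on $U\cap V$}.
\end{equation}
On $U\setminus V$, we have $|\nabla f-\Pi\nabla f|\ge c$ if $\delta$ is small.

Write $\nabla F=\nabla f+we$, where $w\ge0$. Then $\nabla F\ne0$ on $U\cap V$
by~\eqref{near-eq}, and $|\nabla F|\ge c$ on $U\setminus V$. This proves the
assertion about critical points.

Let $\nu=\nabla F/|\nabla F|$ and $T=\nu^\perp$. By~\eqref{level-eq}, it remains to
show that $\Ll_TF>0$ on the level sets in question. On $\{r\ge\delta/2\}$, the function
$F$ converges smoothly to $f$ as $\eps\to0$, so the desired inequalities hold there
for small $\eps$. Suppose then that $r\le\delta/2$, so that $w=\eps/r$. We have
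\[
  \tr_T(P-e\otimes e)=(m-j-|P\nu|^2)-(1-\langle\nu,e\rangle^2)
      \ge\langle\nu,e\rangle^2-|P\nu|^2 .
\]
This is where $j\le m-1$ is used. By~\eqref{hess-eq},
\begin{equation}\label{key-eq}
   \Ll_TF\ge\Ll_Tf+\frac wr\left(\langle\nu,e\rangle^2-|P\nu|^2\right)-Cw .
\end{equation}
Let $\eta>0$ be a small constant, to be chosen independently of $\eps$.

\smallskip
\noindent{\it Case 1: $w\ge\eta$.}
Here $r\le\eps/\eta$. For small $\eps$, \eqref{normal-eq} gives
$\langle\nabla F,e\rangle\ge w/2$, while $|\nabla F|\le w+C$. Thus
\[
    \langle\nu,e\rangle\ge\frac{\eta}{2(\eta+C)},
    \qquad
    |P\nu|\le\frac{2Cr}{\eta}.
\]
So for small $\eps$, the right side of~\eqref{key-eq} is at least $w(c_\eta/r-C)-C$,
where $c_\eta>0$. This is positive if $\eps$ is small enough.

\smallskip
\noindent{\it Case 2: $w\le\eta$.}
Outside $V$, we have $|P\nu|\le Cr$ by~\eqref{normal-eq}, so~\eqref{key-eq} gives
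\begin{equation}\label{flat-eq}
     \Ll_TF\ge\Ll_Tf-C\eta .
\end{equation}
For assertion~\eqref{state-item}, we need only consider points where $F=0$. At such
points,
\[
    0\le f=\eps\log(\delta/r)\le\eps\log(\delta\eta/\eps),
\]
which tends to $0$ with $\eps$. So these points lie outside $V$ and close to
$\partial L$. Also, $\nu$ is within $C\eta$ of $\nabla f/|\nabla f|$. Since $L$ is
$X$-mean-convex, \eqref{level-eq} gives $\Ll_Tf\ge c-C\eta$ for small $\eps$. Thus
$\Ll_TF>0$ by~\eqref{flat-eq}, provided $\eta$ was chosen small.

For assertion~\eqref{levels-item}, \eqref{iso-eq} implies that
$|P\nu|\le\langle\nu,e\rangle$ in $V$. So~\eqref{flat-eq} holds in $V$ as well. Since
$\Ll_Tf\ge\Ll f\ge c$, we again get $\Ll_TF>0$ for small $\eta$.

\smallskip
All constants depend only on finitely many derivatives of the data and on the
positive lower bounds used above. This gives the asserted uniformity.
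\end{proof}

We say that $S'$ is obtained from $S$ by {\bf attaching $q$}. By the uniformity in
the lemma, the states given by different small choices of $(\delta,\eps)$ are joined
by paths of states.

\begin{proof}[Proof of Theorem~\ref{handle-theorem}]
We define $c(S)$ for all states $S$, and then set $c(K,f)=c(K,\emptyset,f)$.

\smallskip
\noindent{\it Definition of $c$ and proof of~\eqref{path-item}.}
We use induction on the number $k$ of critical points, proving at each stage that
$c$ is constant along paths of states. If $k=0$, let $c(K,L,f)=[L]$. This is clearly
constant along paths.

If $k\ge1$, let $c(S)=c(S')$, where $S'$ is obtained by attaching a critical point
with the lowest critical value. By induction, this does not depend on
$(\delta,\eps)$. Suppose that $q_1$ and $q_2$ both have the lowest critical value.
Their disks are disjoint, so for small $\delta$ the two
modifications~\eqref{pole-eq} take place in disjoint tubes. After either point is
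attached, the other still has the lowest critical value and has the same disk.
Attaching both gives the same state in either order. Hence $c(S)$ is well defined.

Now let $S_s$ be a path of states with $k$ critical points, and fix $s_0$. For $s$
near $s_0$, a lowest critical point of $S_s$ is the continuation of some lowest
critical point $q$ of $S_{s_0}$. For each such $q$, attaching its continuations with
fixed small $(\delta,\eps)$ gives a path of states with $k-1$ critical points. By
induction, $c(S_s)=c(S_{s_0})$ for $s$ near $s_0$.

\smallskip
\noindent{\it Proof of~\eqref{sweep-item}.}
Let $S=(K,L,f)$ be a state, let $b\in(0,f(\partial K))$ be a regular value, and write
$S^b=(K,\,L\cup\{f\le b\},\,f-b)$. We claim that
\begin{equation}\label{raise-eq}
   \text{if $\Ll f>0$ on $\{0\le f\le b\}$, then $c(S)=c(S^b)$.}
\end{equation}
Note that $S^b$ is then a state by~\eqref{level-eq}.

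We first normalize $f$ near each critical point $q$ below level $b$. In normal
coordinates $x$ at $q$, let $Q\ge0$ be the quadratic form such that adding
$\nabla^2Q$ to $\nabla^2f(q)$ raises all the positive eigenvalues to the largest one
and leaves the negative ones unchanged. Given $\tau>0$, there is a cutoff function
$\chi$ with values in $[0,1]$, equal to $1$ near $q$ and supported in an arbitrarily
small ball, such that
\[
    |x||\nabla\chi|+|x|^2|\nabla^2\chi|\le\tau .
\]
(Take $\chi$ to be a slowly varying function of $\log|x|$.) For $s\in[0,1]$, let
$A=\nabla^2f(q)+s\chi\nabla^2Q$. These matrices are uniformly invertible, and
$A\ge\nabla^2f(q)$. On a small enough ball, $f+s\chi Q$ has Hessian $A+O(\tau)$ and
gradient $Ax+O(\tau|x|)$. So for small $\tau$, this deformation preserves $\Ll f>0$ and
creates no critical points. It changes neither $c(S)$ nor $S^b$. Thus we may assume
that the positive eigenvalues at each such $q$ are equal. After a further small
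perturbation, we may also assume that the critical values below $b$ are distinct.

By subdividing $[0,b]$, it suffices to prove~\eqref{raise-eq} when $\{0\le f\le b\}$
contains at most one critical point. If it contains none, then the states $S^t$,
$0\le t\le b$, form a path from $S$ to $S^b$. If it contains one, let $S'$ be obtained
by attaching that point. By Lemma~\ref{pole-lemma}\eqref{levels-item}, the triples
\[
    (K,\,L\cup\{F\le t\},\,F-t),\qquad 0\le t\le b,
\]
form a path of states starting at $S'$. The path ends at $S^b$, because $F\le f$ and
$F=f$ near $\{f\ge b\}$. Thus $c(S)=c(S')=c(S^b)$, which proves~\eqref{raise-eq}.

If $f$ is a sweepout, choose $b$ larger than all the critical values. Then
$c(K,f)=[\{f\le b\}]$ by~\eqref{raise-eq}. The regions $\{f\le t\}$ with
$b\le t\le f(\partial K)$ are $X$-mean-convex, so this class is $[K]$.

\smallskip
\noindent{\it Proof of~\eqref{birth-item}.}
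By~\eqref{path-item} and Theorem~\ref{cerf-theorem}, it is enough to find one path
starting at $f$ that has a single birth of type $j$ and along which $c$ does not
change. In particular, we may first deform $f$ through Morse functions.

We begin with a model. Write points of $\RR^{m+1}$ as $(y,z)\in\RR^{m-1}\times\RR^2$.
Since $j+1\le m-1$, there are functions $\beta_s$ on $\RR^{m-1}$, $s\in[0,1]$,
supported in the unit ball and with $\beta_0=0$, such that the path $|y|^2+\beta_s(y)$
is Morse except for a single birth of type $j$. Let $\chi(z)$ be compactly supported
and equal to $1$ near $0$, and put
\[
     u_s(y,z)=|y|^2+\Lambda|z|^2+\chi(z)\beta_s(y).
\]
If $\Lambda$ is large, then $\langle z,\nabla_zu_s\rangle>0$ for $z\ne0$. So all
critical points lie in $\{z=0\}$, and the path $u_s$ also has a single birth of type
$j$. Every hyperplane $T$ contains a line in the $z$-plane, so
$\tr_T\nabla^2u_s\ge2\Lambda-C$, with $C$ independent of $\Lambda$. Fix $\Lambda$ so
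large that this is at least $1$. Fix $B$ so that $u_s<B$ on the supports of the
functions $\chi\beta_s$, for all $s$.

Using the Morse lemma and an isotopy, deform $f$ so that it has a unique global
minimum $q$, and so that $f=f(q)+u_0$ near $q$ in normal coordinates $x=(y,z)$. For
small $\rho>0$, let
\[
      f_s(x)=f(q)+\rho^2u_s(x/\rho)
\]
near $q$, and let $f_s=f$ elsewhere. Then $f_0=f$, and the path $f_s$ has a single
birth of type $j$. Let $b=f(q)+\rho^2B$. For small $\rho$, the set $\{f_s\le b\}$ is
an ellipsoid of size $O(\rho)$ that does not depend on $s$. On it, the metric is nearly
Euclidean and $|\nabla f_s|=O(\rho)$, so $\Ll f_s>0$. Also, $f_s=f$ near $\{f\ge b\}$.
By~\eqref{raise-eq},
\[
    c(K,f_0)=c(K,\{f\le b\},f-b)=c(K,f_1).\qedhere
\]
\end{proof}

\begin{thebibliography}{BHH21}

\bibitem[BHH19]{BHH2}
R.~Buzano, R.~Haslhofer, and O.~Hershkovits,
\emph{The moduli space of two-convex embedded tori},
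Int. Math. Res. Not. (2019), 392--406.

\bibitem[BHH21]{BHH1}
R.~Buzano, R.~Haslhofer, and O.~Hershkovits,
\emph{The moduli space of two-convex embedded spheres},
J. Differential Geom. \textbf{118} (2021), 189--221.

\bibitem[BM23]{BM}
R.~Buzano and S.~Maillot,
\emph{Mean curvature flow and Heegaard surfaces in lens spaces},
preprint, 2023.

\bibitem[Car88]{Carr}
R.~Carr,
\emph{Construction of manifolds of positive scalar curvature},
Trans. Amer. Math. Soc. \textbf{307} (1988), 63--74.

\bibitem[Cer70]{Cerf}
J.~Cerf,
\emph{La stratification naturelle des espaces de fonctions diff\'erentiables
r\'eelles et le th\'eor\`eme de la pseudo-isotopie},
Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

\bibitem[CE12]{CE}
K.~Cieliebak and Y.~Eliashberg,
\emph{From Stein to Weinstein and back},
Amer. Math. Soc. Colloq. Publ. \textbf{59}, 2012.

\bibitem[Fre22]{Frenck}
G.~Frenck,
\emph{The action of the mapping class group on metrics of positive scalar
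curvature},
Math. Ann. \textbf{382} (2022), 1143--1180.

\bibitem[Gom91]{Gompf}
R.~E.~Gompf,
\emph{Killing the Akbulut--Kirby $4$-sphere, with relevance to the
Andrews--Curtis and Schoenflies problems},
Topology \textbf{30} (1991), 97--115.

\bibitem[Gro14]{Gromov}
M.~Gromov,
\emph{Plateau--Stein manifolds},
Cent. Eur. J. Math. \textbf{12} (2014), 923--951.

\bibitem[HL12]{HL}
F.~R.~Harvey and H.~B.~Lawson, Jr.,
\emph{Geometric plurisubharmonicity and convexity: an introduction},
Adv. Math. \textbf{230} (2012), 2428--2456.

\bibitem[Hat75]{Hatcher}
A.~E.~Hatcher,
\emph{Higher simple homotopy theory},
Ann. of Math. (2) \textbf{102} (1975), 101--137.

\bibitem[HW19]{HW1}
O.~Hershkovits and B.~White,
\emph{Sharp entropy bounds for self-shrinkers in mean curvature flow},
Geom. Topol. \textbf{23} (2019), 1611--1619.

\bibitem[HW23]{HW2}
O.~Hershkovits and B.~White,
\emph{Avoidance for set-theoretic solutions of mean-curvature-type flows},
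Comm. Anal. Geom. \textbf{31} (2023), 31--67.

\bibitem[Hit74]{Hitchin}
N.~Hitchin,
\emph{Harmonic spinors},
Adv. Math. \textbf{14} (1974), 1--55.

\bibitem[Igu88]{Igusa}
K.~Igusa,
\emph{The stability theorem for smooth pseudoisotopies},
$K$-Theory \textbf{2} (1988), 1--355.

\bibitem[LM84]{LM}
H.~B.~Lawson, Jr. and M.-L.~Michelsohn,
\emph{Embedding and surrounding with positive mean curvature},
Invent. Math. \textbf{77} (1984), 399--419.

\bibitem[Mar12]{Marques}
F.~C.~Marques,
\emph{Deforming three-manifolds with positive scalar curvature},
Ann. of Math. (2) \textbf{176} (2012), 815--863.

\bibitem[Mil65]{Milnor}
J.~Milnor,
\emph{Lectures on the $h$-cobordism theorem},
Princeton Univ. Press, 1965.

\bibitem[Pal60]{Palais}
R.~S.~Palais,
\emph{Extending diffeomorphisms},
Proc. Amer. Math. Soc. \textbf{11} (1960), 274--277.

\bibitem[Sha86]{Sha}
J.-P.~Sha,
\emph{$p$-convex Riemannian manifolds},
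Invent. Math. \textbf{83} (1986), 437--447.

\bibitem[Wal14]{Walsh}
M.~Walsh,
\emph{Metrics of positive scalar curvature and generalised Morse functions,
Part II},
Trans. Amer. Math. Soc. \textbf{366} (2014), 1--50.

\bibitem[Whi13]{White-top}
B.~White,
\emph{Topological change in mean convex mean curvature flow},
Invent. Math. \textbf{191} (2013), 501--525.

\bibitem[Wu87]{Wu}
H.~Wu,
\emph{Manifolds of partially positive curvature},
Indiana Univ. Math. J. \textbf{36} (1987), 525--548.

\end{thebibliography}

\end{document}
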